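\documentclass[12pt]{article}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\algrule}[1]{\par\smallskip\noindent\textbf{#1}\quad}

\newcommand{\cvd}{\textsc{Cluster Vertex Deletion}}
\newcommand{\vmc}{\textsc{Vertex Multicut}}
\newcommand{\emc}{\textsc{Edge Multicut}}
\newcommand{\cc}{\textsc{Correlation Clustering}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Grow}{\mathrm{Grow}}
\newcommand{\Lalg}{\mathrm{Lalg}}

\begin{document}

\title{Single-exponential parameterized algorithm for Edge Multicut and
Correlation Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An instance of \emc\ consists of a graph, a set of pairs of vertices, and an
integer $k$, and it asks whether all the pairs can be disconnected by deleting
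at most $k$ edges.
We solve this problem, and the equivalent \cc\ problem on general graphs, in
deterministic $O^*(2^{O(k)})$ time.
The best previous bound was $O^*(k^{O(k)})$.
We also show that the exponent cannot be made sublinear unless
$\mathrm{FPT}=\mathrm{W}[1]$.
For \vmc, which generalizes \cvd, we obtain the same running time on claw-free
and on minor-free graphs, and a 2-approximation with this running time on all
graphs.
\end{abstract}

\section{Introduction}

Let $G$ be a graph and let $\T$ be a set of pairs of distinct vertices, called
\emph{requests}.
A set $S$ of vertices or of edges is a \emph{multicut} if no connected component
of $G-S$ contains both vertices of a request.
The problems \vmc\ and \emc\ ask for a multicut that consists of at most $k$
vertices or at most $k$ edges, respectively.
When every pair of non-adjacent vertices is a request, the components of $G-S$
have to be cliques, and \vmc\ becomes \cvd.
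Thus, \vmc\ is the version of \cvd\ in which the relation between some of the
pairs is unknown.
The analogous version of \textsc{Cluster Editing} is \cc\ on general
graphs~\cite{bansal,bodlaender}.
Here every edge is positive or negative, and we look for a partition of the
vertices with at most $k$ errors, where an error is a positive edge between two
parts or a negative edge inside a part.
This problem is equivalent to \emc~\cite{demaine}.

The running time for \cvd\ has been improved many times.
H{\"u}ffner et al.~\cite{huffner} obtained $O^*(2^k)$,
Boral et al.~\cite{boral} obtained $O^*(1.911^k)$,
and Tsur~\cite{tsur} obtained $O^*(1.811^k)$.
A further improvement is due to Tian et al.~\cite{tian}.
Two recent manuscripts~\cite{claude,openai} report subexponential algorithms
for 3-SAT.
Given these algorithms, \cvd\ and \textsc{Cluster Editing} can be solved in
$O^*(2^{o(k)})$ time~\cite{firbas,kundu}.

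Much less is known when some of the pairs are unknown.
The fixed-parameter tractability of the multicut problems was a long-standing
question, which was settled by Bousquet et al.~\cite{bousquet} and by Marx and
Razgon~\cite{marxrazgon}.
The algorithm of Marx and Razgon takes $O^*(2^{O(k^3)})$ time.
The work of Chitnis et al.~\cite{chitnis} reduced this to $O^*(k^{O(k^2)})$, and
Chu et al.~\cite{chu} recently reached $O^*(k^{O(k)})$.
To our knowledge, no better bound was known for \emc.
Parameterized 2-approximation algorithms were given
in~\cite{marxrazgonapx,lokshtanovapx}.

In this paper we determine the dependence on $k$ for \emc, up to the base of the
exponent.
None of our results relies on the new algorithms for 3-SAT.

\begin{theorem}\label{thm:edge}
\emc\ and \cc\ can be solved in deterministic $O^*(2^{O(k)})$ time.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $g$ be a computable, non-decreasing and unbounded positive function.
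If \emc\ or \cc\ can be solved in $O^*(2^{k/g(k)})$ time, then
$\mathrm{FPT}=\mathrm{W}[1]$.
\end{theorem}

Theorem~\ref{thm:edge} follows from a result on vertex deletion.
For a set of vertices $S$, let $\Nb(S)$ be the family of the distinct
neighborhoods of the components of $G-S$.
We say that $G$ is \emph{$c$-thin} if $\sum_{X\in\Nb(S)}|X|\le c|S|$ for every
$S$.
Line graphs, and more generally claw-free graphs, are 2-thin.
Graphs of bounded degree and graphs that exclude a fixed minor are $O(1)$-thin.

\begin{theorem}\label{thm:vertex}
There are deterministic algorithms with the following properties.
\begin{enumerate}
\item
Given an integer $c\ge1$, the first algorithm solves \vmc\ on $c$-thin graphs in
$O^*(2^{O(ck)})$ time.
\item
On every graph, the second algorithm takes $O^*(2^{O(k)})$ time, and it either
finds a multicut with at most $2k$ vertices or concludes that there is no
multicut with at most $k$ vertices.
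\end{enumerate}
\end{theorem}

We do not obtain an exact single-exponential algorithm for \vmc\ on all graphs,
and we do not optimize the constants.

We follow the outline of Marx and Razgon~\cite{marxrazgon}.
Their algorithm starts from a multicut $W$ that is slightly too large, and
guesses how the unknown solution $S$ partitions $W$.
This step alone has $k^{\Theta(k)}$ branches.
The algorithm then removes the \emph{shadow} of $S$, which consists of the
components of $G-S$ that miss $W$.
Next, it branches until every vertex has only two components to choose from.
The remaining problem is an instance of \textsc{Almost 2-SAT}.
Our contribution is a replacement for the first and third steps.
We show that in every graph, $O(k+|W|)$ yes/no questions about $S$ suffice to
learn the partition of $W$ and a list of two candidate components for every
vertex.
The questions are used for cutting the graph into pieces, each with two
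distinguished components.
We charge the questions to a potential function in which the connectivities of
these two components have different weights.

\section{Preliminaries}

Let $G=(V,E)$ be a graph with $n$ vertices.
For a graph $H$ and a set of vertices $Y$, we denote by $N_H(Y)$ the set of
vertices outside $Y$ that have a neighbor in $Y$, and we let
$N_H[Y]=N_H(Y)\cup Y$.
The subscript is dropped when $H=G$.
We identify a component with its set of vertices, and we call a set
\emph{connected} if it induces a connected graph.
The $O^*$ notation hides factors that are polynomial in the input size.
Parallel edges are allowed in \emc, as they can be subdivided.

Fix a set $W\subseteq V$.
A nonempty connected set $K$ with $N[K]\cap W=\emptyset$ is \emph{important} if
there is no connected set $K'\supsetneq K$ with $N[K']\cap W=\emptyset$ and
$|N(K')|\le|N(K)|$.
In the terminology of~\cite{marx}, $N(K)$ is then an important separator between
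any vertex of $K$ and $W$.
We use three known results.

\begin{lemma}[\cite{chen,marxrazgon}]\label{lem:important}
Every vertex belongs to at most $4^d$ important sets $K$ with $|N(K)|\le d$.
These sets can be listed in $O^*(4^d)$ time.
\end{lemma}

The next lemma is the construction of almost $\tau$-wise independent bits, with
error $2^{-\tau-1}$.

\begin{lemma}[\cite{alon,naor}]\label{lem:space}
Given $r$ and $\tau$, one can construct in $2^{O(\tau)}r^{O(1)}$ time a multiset
$\Omega\subseteq\{0,1\}^r$ with the following property.
For every $j\le\tau$, a random element of $\Omega$ takes any prescribed values
on any $j$ coordinates with probability between $\frac12 2^{-j}$ and
$\frac32 2^{-j}$.
\end{lemma}

\begin{lemma}[Razgon and O'Sullivan~\cite{razgon}]\label{lem:2sat}
Consider a formula whose clauses have at most two literals and are marked as
\emph{hard} or \emph{soft}.
In $O^*(2^{O(k)})$ time one can find an assignment that satisfies the hard
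clauses and violates at most $k$ soft clauses, if there is one.
\end{lemma}

This is the \textsc{Almost 2-SAT} problem.
A hard clause is simulated by $k+1$ copies, and an empty soft clause is removed
by decreasing $k$.

\section{Labeling schemes}\label{sec:schemes}

In this section and the next, $W$ is an arbitrary set of vertices and there are
no requests.
A \emph{labeling scheme} is a triple $(D,\ell,L)$, where $D\subseteq V$, $\ell$
assigns a label to every vertex of $W$, and $L$ assigns a list of at most two
labels to every vertex of $V$.
The scheme \emph{fits} a set $S\subseteq V\setminus W$ if the following hold.
\begin{enumerate}
\item
$D\subseteq S$.
\item
For $w,w'\in W$, we have $\ell(w)=\ell(w')$ if and only if $w$ and $w'$ are in
the same component of $G-S$.
\item
If $K$ is the component of $G-S$ that contains $w\in W$, then $\ell(w)\in L(v)$
for every $v\in N[K]\setminus D$.
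\end{enumerate}
A component of $G-S$ that contains a vertex $w\in W$ is called a \emph{main}
component, and $\ell(w)$ is its label.
Our main tool is the following theorem.

\begin{theorem}\label{thm:schemes}
Given $G$, $W$ and $k$, one can compute in $O^*(2^{32k+2|W|})$ time a family of
at most $2^{32k+2|W|}$ labeling schemes such that every set
$S\subseteq V\setminus W$ of size at most $k$ is fitted by one of them.
\end{theorem}

To prove the theorem, fix such a set $S$.
We describe an algorithm that does not know $S$ but may ask yes/no questions
about it.
The family is obtained by running this algorithm with every possible sequence of
answers.

The algorithm uses a procedure $\Grow(H,P,F,p)$, which is a variant of the
branching that enumerates important separators~\cite{chen}.
Here $H$ is an induced subgraph of $G$, $P$ and $F$ are sets of vertices of $H$,
and $p$ is a vertex of $H-S$.
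Let $R$ be the (unknown) component of $H-S$ that contains $p$.
We require that $N_H[R]\cap F=\emptyset$.
For a set $Y$ of vertices of $H$, define
\[ f(Y)=|N_H(Y)|+|Y\cap P|. \]
The function $f$ is submodular.

The procedure maintains a set $I$ of vertices known to be in $R$ and a set $O$
of vertices known to be outside $R$.
Initially, $I=\{p\}$ and $O=\emptyset$.
A set $Y$ is \emph{admissible} if $I\subseteq Y$ and $Y$ is disjoint from
$O\cup N_H[F]$.
Note that $R$ is always admissible, and that the admissible sets are closed
under union and intersection.
Hence, there is an admissible set $U$ that minimizes $f$ and contains all the
other minimizers.
It can be found in polynomial time by submodular minimization.
The procedure repeatedly computes $U$ and applies the first rule that is
applicable.

\algrule{G1}
If there is a vertex $v\in N_H(U)\setminus O$, ask whether $v\in R$.
Add $v$ to $I$ if the answer is yes, and to $O$ otherwise.

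\algrule{G2}
Ask for every $v\in U\cap P$ whether $v\in R$, and add $v$ to $I$ if so.
Return $(I,U)$.

\begin{lemma}\label{lem:grow}
The pair $(I,U)$ returned by $\Grow$ has the following properties.
\begin{enumerate}
\item
$I\subseteq R\subseteq U$, $I\cap P=R\cap P$, and $N_H[U]\cap F=\emptyset$.
\item
$f(Y)\ge f(U)$ for every $Y$ such that $I\subseteq Y\subseteq U$.
\item
The number of questions is at most $2f(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
When Rule~G2 is applied, $N_H(U)\subseteq O$.
The set $R$ is connected, contains $p$, and is disjoint from $O$, so
$R\subseteq U$.
The rest of the first property is immediate.
The second property holds since such a set $Y$ is admissible.

Consider an application of Rule~G1.
A negative answer does not change $U$.
After a positive answer, the admissible sets are the old ones that contain $v$.
None of them was a minimizer, so the minimum of $f$ increases by at least~1.
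Let $U'$ be the new maximal minimizer.
The set $U\cap U'$ was admissible before the answer, and therefore
\[ f(U\cup U')\le f(U')+f(U)-f(U\cap U')\le f(U'). \]
Since $U\cup U'$ is admissible after the answer, we get $U\subseteq U'$.
Thus $U$ only grows, and a vertex that was added to $O$ stays in $N_H(U)$.
It follows that, for the final set $U$, Rule~G1 receives at most $f(U)$ positive
answers and at most $|N_H(U)|$ negative answers.
Rule~G2 asks $|U\cap P|$ questions.
\end{proof}

\section{Algorithm for finding a labeling scheme}\label{sec:lalg}

We now describe the algorithm, which is denoted $\Lalg$.
A \emph{cell} is a tuple $(C,A,B,P)$, where $C\subseteq V$ and $A,B,P$ are
disjoint subsets of $C$.
The vertices of $C$ are the vertices of the cell, and the vertices of
$A\cup B\cup P$ are its \emph{pins}.
The sets $A$ and $B$, when nonempty, are the \emph{anchors} of the cell.
The algorithm maintains a set $D$ and a list of cells with the following
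invariants.
\begin{enumerate}
\item[(I1)]
$D\subseteq S$, the union of the cells is $V\setminus D$, and every edge of
$G-D$ has both endpoints in some cell.
\item[(I2)]
No pin is in $S$.
A vertex that belongs to $W$ or to more than one cell is a pin of every cell
that contains it.
\item[(I3)]
Every anchor is contained in one component of $G-S$.
\item[(I4)]
For every cell $(C,A,B,P)$, no component of $G[C]-S$ intersects two of the sets
$A$, $B$ and $P$.
\end{enumerate}
Initially, $D=\emptyset$ and the only cell is $(V,\emptyset,\emptyset,W)$.
The algorithm applies Rule~L1 as long as possible, and then it applies Rule~L2.

\algrule{L1}
Take a cell $(C,A,B,P)$ with $P\ne\emptyset$ and a vertex $p\in P$.
Let $H=G[C]$ and $(I,U)=\Grow(H,P,A\cup B,p)$.
Using two questions for each vertex, partition $N_H(U)$ into four sets:
the set $M_S$ of vertices in $S$,
the set $M_A$ of vertices that are connected to $A$ in $H-S$,
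the set $M_B$ of vertices that are connected to $B$ in $H-S$,
and the set $M_P$ of the remaining vertices.
Add $M_S$ to $D$, and replace the cell with an \emph{outer cell}
$(C_1,A_1,B_1,P_1)$ and an \emph{inner cell} $(C_2,A_2,B_2,P_2)$, where
\begin{align*}
C_1&=C\setminus(U\cup M_S), & C_2&=N_H[U]\setminus M_S,\\
A_1&=A\cup M_A, & A_2&=I,\\
B_1&=B\cup M_B, & B_2&=M_A,\\
P_1&=(P\setminus U)\cup M_P, & P_2&=((P\cap U)\setminus I)\cup M_B\cup M_P.
\end{align*}

\algrule{L2}
Form a graph on the anchors of all the cells, in which two anchors are adjacent
if they intersect.
Give a different label to every component of this graph.
For $w\in W$, let $\ell(w)$ be the label of an anchor that contains $w$.
For $v\notin D$, choose a cell that contains $v$ and let $L(v)$ be the set of
labels of its anchors.
For $v\in D$, let $L(v)=\emptyset$.
Return $(D,\ell,L)$.

\smallskip
Note the shift of roles in the inner cell.
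The new component becomes the first anchor, the old first anchor becomes the
second, and the old second anchor turns into ordinary pins.

\begin{lemma}\label{lem:invariants}
Rule~L1 is well defined and it preserves the invariants.
\end{lemma}
\begin{proof}
Let $R$ be the component of $H-S$ that contains $p$.
By~(I4), $R$ is disjoint from $A\cup B$.
So is $N_H(R)\subseteq S$, by~(I2).
Hence, the call to $\Grow$ is valid.
By~(I4), the sets $M_A$ and $M_B$ are disjoint.
By Lemma~\ref{lem:grow}, (I2) and~(I4),
\begin{equation}\label{eq:boundary}
N_H[U]\cap(A\cup B)=\emptyset \quad\text{and}\quad N_H(U)\cap P\subseteq M_P.
\end{equation}

The vertices of $M_S$ are not pins, so they do not belong to any other cell.
An edge of $H-M_S$ is inside $C_2$ if it has an endpoint in $U$, and it is
inside $C_1$ otherwise.
This gives~(I1).
The new pins are not in $S$.
An old pin is a pin of each new cell that contains it, and the vertices of
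$C_1\cap C_2=M_A\cup M_B\cup M_P$ are pins of both new cells.
This gives~(I2).
Invariant~(I3) follows from $I\subseteq R$ and the definitions of $M_A$ and
$M_B$.

For~(I4), it suffices to consider the components of $H-S$.
The set $A_1$ lies in components that intersect $A$, the set $B_1$ lies in
components that intersect $B$, and $P_1$ lies in components that intersect
neither.
In the inner cell, $A_2$ lies in $R$, and $B_2$ lies in components that
intersect $A$.
The set $P_2$ avoids the latter components.
It also avoids $R$, since $R\subseteq U$ and $R\cap P\subseteq I$.
\end{proof}

\begin{lemma}\label{lem:fits}
The scheme returned by Rule~L2 fits $S$.
\end{lemma}
\begin{proof}
When Rule~L2 is applied, every pin of a cell is in one of its anchors.
By~(I2), a vertex that is a pin of one cell is a pin of every cell that contains
it, so we simply call it a pin.
A vertex outside $D$ that is not a pin belongs to a single cell, and by~(I1)
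this cell contains all its neighbors outside $D$.
Therefore, a path in $G-D$ whose internal vertices are not pins is contained in
one cell.

Anchors with the same label are in the same component of $G-S$, by~(I3).
Conversely, consider a path in $G-S$ between two anchors, and split it at its
pins.
Each part is contained in a cell, and by~(I4) its two ends are in the same
anchor of this cell.
Hence, the two anchors have the same label.
This proves the second condition in the definition of fitting, and the first
condition is part of~(I1).

Let $K$ be a main component and let $v\in N[K]\setminus D$.
All the anchors inside $K$ have the label of $K$.
If $v$ is a pin, then $v\in K$ and $v$ is in an anchor of the cell chosen for
it.
Otherwise, take a shortest path in $G[K\cup\{v\}]$ from $v$ to a pin.
This path is contained in the unique cell of $v$, and it ends in an anchor of
this cell that lies in $K$.
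In both cases, the label of $K$ is in $L(v)$.
\end{proof}

\section{The main algorithm}\label{sec:main}

In this section we describe the two algorithms of Theorem~\ref{thm:vertex}.
All multicuts in this section are sets of vertices.

Both algorithms use iterative compression~\cite{reed}.
They process the requests one at a time, and keep a multicut for the processed
requests.
Its size is at most $k$ in the exact algorithm and at most $2k$ in the
approximation algorithm.
To process a request, add one of its vertices to the current multicut, and
denote the resulting set by $W$.
For every $W_0\subseteq W$ of size at most $k$, apply the following rules.

\algrule{R1}
Delete the vertices of $W_0$ from $G$ and from $W$, and decrease $k$ by $|W_0|$.

\algrule{R2}
Delete the components of $G$ that do not intersect $W$.
Drop the requests that contain a deleted vertex.

\smallskip
We call the result a \emph{compression instance}.
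In such an instance, $W$ is a multicut and it intersects every component.
A \emph{solution} is a multicut of size at most $k$ that is disjoint from $W$.
If the processed requests have a multicut $S$ within the original budget, then
the instance for $W_0=S\cap W$ has a solution.
Moreover, adding $W_0$ to a multicut of a compression instance gives a multicut
for the processed requests.
It therefore suffices to find a multicut of size at most $k$ (respectively,
$2k$) in a compression instance that has a solution.
If this fails for all $W_0$, the algorithm returns `no'.

If the input graph is $c$-thin, let $t$ be $c$ times the original parameter.
The components of $G-S$ in a compression instance are components of the input
graph minus $S\cup W_0$.
Hence,
\begin{equation}\label{eq:thin}
\sum_{X\in\Nb(S)}|X|\le t \quad\text{for every solution $S$.}
\end{equation}

The \emph{shadow} of $S$ is the union of the components of $G-S$ that are not
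main.
The following lemma is essentially from~\cite{marxrazgon}.

\begin{lemma}\label{lem:closest}
If there is a solution, then there is a solution $S$ such that every vertex of
$S$ has a neighbor in a main component, and every other component of $G-S$ is
important.
\end{lemma}
\begin{proof}
For a solution $S$, let $R(S)$ be the union of its main components.
Choose $S$ such that $R=R(S)$ has minimum size.
Every path between the vertices of a request intersects $W$.
Thus $N(R)\subseteq S$ is also a solution, with the same main components, and we
may assume that $S=N(R)$.

Suppose that a component $K$ in the shadow is not important, and let $K'$ be a
set that shows this.
Let $S'=(S\setminus N(K))\cup N(K')$.
Then $|S'|\le|S|$ and $S'\cap W=\emptyset$.
A path in $G-S'$ that contains a vertex of $W$ does not enter $N[K']$.
Since $N(K)\subseteq N[K']$, this path avoids $S$.
Therefore, $S'$ is a solution and $R(S')\subseteq R$.
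By the choice of $S$, we have $R(S')=R$, so $S=N(R)\subseteq S'$.
However, $K'$ contains a vertex of $N(K)$, and this vertex is in
$S\setminus S'$, a contradiction.
\end{proof}

We cover the shadow by sampling important sets~\cite{marxrazgon}.
As in the work of Lokshtanov and Marx~\cite{lokshtanovmarx}, the sampling
probability decreases exponentially with the size of the boundary.
This is the only place where thinness is used.

\begin{lemma}\label{lem:shadow}
Given a compression instance that satisfies~\eqref{eq:thin}, one can compute in
$O^*(2^{O(k+t)})$ time a family $\mathcal{Z}$ of subsets of $V\setminus W$ with
the following property.
If there is a solution, then there are a solution $S$ and a set
$Z\in\mathcal{Z}$ such that $Z$ contains the shadow of $S$ and
$Z\cap S=\emptyset$.
\end{lemma}
\begin{proof}
Using Lemma~\ref{lem:important}, list the important sets $K$ with $|N(K)|\le k$,
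and let $\mathcal{X}$ be the family of their neighborhoods.
These neighborhoods are nonempty by Rule~R2.
Assign $3|X|$ private coordinates to every $X\in\mathcal{X}$, and apply
Lemma~\ref{lem:space} with $\tau=3t+3k$.
For $\omega,\omega'\in\Omega$, we say that $X$ \emph{survives} if $\omega$ is~0
on all the coordinates of $X$.
It is \emph{selected} if, in addition, $\omega'$ is~0 on the first coordinate of
$X$.
For each pair $\omega,\omega'$, add to $\mathcal{Z}$ the union of the important
sets whose neighborhoods are selected.

Let $S$ be the solution from Lemma~\ref{lem:closest}.
Call $X\in\mathcal{X}$ \emph{good} if it is the neighborhood of a component in
the shadow, and \emph{bad} if it is the neighborhood of an important set that
intersects $S$.
No set is both good and bad.
Indeed, a good set is contained in $S$, and every $s\in S$ has a path to $W$
that avoids $S\setminus\{s\}$.
It suffices to find a pair $\omega,\omega'$ that selects all the good sets and
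no bad set.

By~\eqref{eq:thin}, the good sets have at most $3t$ coordinates in total.
Choose $\omega$ at random, conditioned on the survival of all the good sets.
By Lemma~\ref{lem:space}, this event has positive probability, and under it a
bad set $X$ survives with probability at most $3\cdot8^{-|X|}$.
By Lemma~\ref{lem:important}, the expected number of surviving bad sets is at
most $3k\sum_{d\ge1}4^d8^{-d}=3k$.
Fix $\omega$ for which all the good sets and at most $3k$ bad sets survive.
We now need to prescribe at most $t+3k$ coordinates of $\omega'$, so a suitable
$\omega'$ exists.
\end{proof}

Let $(D,\ell,L)$ be a labeling scheme and let $Z\subseteq V\setminus W$.
For $v\notin Z$, define $\pi(v)=\{v\}$.
For $v\in Z$, define $\pi(v)=N(K)$, where $K$ is the component of $G[Z]$ that
contains $v$.
The formula $\varphi(L,Z)$ has a variable $y_{v,i}$ for every $v\notin Z$ and
$i\in L(v)$, and the following clauses.
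\begin{enumerate}
\item
A soft clause $\bigvee_{i\in L(v)}y_{v,i}$ for every $v\notin Z$.
\item
A hard clause $\neg y_{u,i}\vee\neg y_{v,j}$ for all $i\in L(u)$ and $j\in L(v)$
with $i\ne j$, whenever the distinct vertices $u,v\notin Z$ are joined by a path
whose internal vertices are in $Z$.
\item
A hard clause $\neg y_{u,i}\vee\neg y_{v,i}$ for every request $\{s,s'\}$ and
all $u\in\pi(s)$, $v\in\pi(s')$ and $i\in L(u)\cap L(v)$.
\end{enumerate}
The \emph{cost} of an assignment that satisfies the hard clauses is the number
of soft clauses that it violates.

\begin{lemma}\label{lem:exact}
An assignment of $\varphi(L,Z)$ of cost $q$ gives a multicut of size $q$.
Conversely, let $S$ be a solution that is fitted by $(D,\ell,L)$, and suppose
that $Z$ contains the shadow of $S$ and is disjoint from $S$.
Then $\varphi(L,Z)$ has an assignment of cost $|S|$.
\end{lemma}
\begin{proof}
Given an assignment, let $S'$ be the set of vertices whose soft clauses are
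violated.
Suppose that $G-S'$ has a path between the vertices $s,s'$ of a request.
This path intersects $W$, so it has vertices outside $Z$.
Denote them by $v_1,\ldots,v_r$, in order, and choose a true variable for each
of them.
By the clauses of the second type, all the chosen variables have the same label.
Since $v_1\in\pi(s)$ and $v_r\in\pi(s')$, a clause of the third type is
violated, a contradiction.

For the converse, set $y_{v,i}$ to true exactly when $v$ is in a main component
with label $i$.
Every vertex outside $Z\cup S$ is in a main component whose label is in its
list.
Hence, only the soft clauses of the vertices of $S$ are violated.
As $Z\cap S=\emptyset$, two vertices outside $S$ that are joined through $Z$ are
in the same component of $G-S$.
For the same reason, a vertex of $\pi(s)\setminus S$ is in the same component as
$s$.
Different main components have different labels, so the hard clauses are
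satisfied.
\end{proof}

The approximation algorithm uses a formula $\psi(D,\ell)$, which is similar in
spirit to the one in~\cite{marxrazgonapx}.
It has variables $x_{v,i}$ and $z_{v,i}$ for every $v\notin D$ and every label
$i$ of a vertex of $W$.
The soft clauses are $z_{v,i}\to x_{v,i}$.
The hard clauses are $x_{w,\ell(w)}$ for $w\in W\setminus D$, the clauses
$x_{u,i}\to z_{v,i}$ for every ordered pair $u,v$ of adjacent vertices of $G-D$,
and the clauses $\neg x_{s,i}\vee\neg x_{s',i}$ for every request $\{s,s'\}$
that is disjoint from $D$.

\begin{lemma}\label{lem:apx}
An assignment of $\psi(D,\ell)$ of cost $q$ gives a multicut of size at most
$|D|+q$.
If $(D,\ell,L)$ fits a solution, then there is an assignment of cost at most
$2(k-|D|)$.
\end{lemma}
\begin{proof}
Let $S'$ consist of $D$ and the vertices that have a violated soft clause.
A path in $G-S'$ between the vertices of a request contains some $w\in W$.
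Then $x_{v,\ell(w)}$ is true for every vertex $v$ of the path, which violates a
hard clause.
Thus $S'$ is a multicut.

Now suppose that the scheme fits a solution $S$, and let $K_i$ be the main
component with label $i$.
Set $x_{v,i}$ to true when $v\in K_i$, and set $z_{v,i}$ to true when
$v\in N[K_i]$.
The hard clauses are satisfied.
The soft clause of $v$ and $i$ is violated only if $v\in N(K_i)\setminus D$.
In this case $v\in S\setminus D$ and $i\in L(v)$, so the cost is at most
$2|S\setminus D|$.
\end{proof}

On a compression instance, the exact algorithm applies Rule~B1 and the
approximation algorithm applies Rule~B2.
The formulas are solved by Lemma~\ref{lem:2sat}, and the algorithm returns the
first multicut that it obtains.

\algrule{B1}
For every scheme $(D,\ell,L)$ from Theorem~\ref{thm:schemes} and every
$Z\in\mathcal{Z}$, search for an assignment of $\varphi(L,Z)$ of cost at most
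$k$.

\algrule{B2}
For every scheme $(D,\ell,L)$ from Theorem~\ref{thm:schemes} with $|D|\le k$,
search for an assignment of $\psi(D,\ell)$ of cost at most $2(k-|D|)$.

\smallskip
The exact algorithm differs from the algorithm of~\cite{marxrazgon} in three
ways.
\begin{enumerate}
\item
It does not enumerate the partitions of $W$. The partition is a part of the
labeling scheme.
\item
It does not branch to instances in which every component of $G-W$ has at most
two neighbors in $W$. The lists $L(v)$ take the place of this step.
\item
Its shadow removal is analyzed in terms of the total size of the boundaries.
\end{enumerate}

\section{Analysis}

\subsection{Analysis of the algorithm of Section~\ref{sec:lalg}}

Let $(C,A,B,P)$ be a cell and let $Q\in\{A,B\}$.
Define $\lambda(Q)$ to be the minimum of $|N_{G[C]}(Y)|$ over the sets
$Y\subseteq C$ such that the pins in $Y$ are exactly the vertices of $Q$.
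The \emph{weight} of the cell is $2\lambda(A)+\lambda(B)$.
Let $\Phi$ be the total weight of the cells plus $4|D|$.
Initially, $\Phi=0$.

\begin{lemma}\label{lem:bounded}
$\Phi\le4k$ throughout the run of $\Lalg$.
\end{lemma}
\begin{proof}
Let $Y$ be the union of the components of $G[C]-S$ that intersect $Q$.
By~(I2) and~(I4), the pins in $Y$ are the vertices of $Q$.
Hence $\lambda(Q)\le|S\cap C|$, and the weight of the cell is at most
$3|S\cap C|$.
By~(I1) and~(I2), the sets $S\cap C$ and the set $D$ are pairwise disjoint
subsets of $S$.
\end{proof}

Consider an application of Rule~L1.
Using the notation of this rule, let $R$ be the component of $H-S$ that contains
$p$, and define
\[ \rho=|P\cap R| \quad\text{and}\quad m=f(U)-\rho. \]
We have $\rho\ge1$, and since $R\subseteq U$ we have $m\ge|N_H(U)|$.

\begin{lemma}\label{lem:gain}
The application increases $\Phi$ by at least $m$.
\end{lemma}
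\begin{proof}
Let $\alpha=\lambda(A)$ and $\beta=\lambda(B)$ in the old cell.
Let $\alpha_j=\lambda(A_j)$ and $\beta_j=\lambda(B_j)$ in the new cells, and
let $H_j=G[C_j]$.
Denote $\sigma=|M_S|$.
We prove four inequalities:
\begin{align}
\alpha_2&\ge m-\sigma, \label{eq:a}\\
\alpha&\le\alpha_1+|M_A|+\sigma, \label{eq:b}\\
\beta&\le\beta_1+|M_B|+\sigma, \label{eq:c}\\
\alpha&\le\alpha_1+\beta_2+\sigma. \label{eq:d}
\end{align}

Let $Y$ be a set that attains $\alpha_2$.
All the vertices of $C_2\setminus U$ and of $P\cap C_2$ are pins of the inner
cell.
Therefore, $I\subseteq Y\subseteq U$ and $Y\cap P=I\cap P=R\cap P$.
Also, $N_H(Y)\subseteq N_{H_2}(Y)\cup M_S$.
By Lemma~\ref{lem:grow}, $f(U)\le f(Y)\le\alpha_2+\sigma+\rho$, which
is~\eqref{eq:a}.

Let $Y_1$ be a set that attains $\alpha_1$, and let $Y=Y_1\setminus M_A$.
By~\eqref{eq:boundary}, the old pins in $Y$ are exactly the vertices of $A$.
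The set $Y$ is disjoint from $N_H[U]$, so it has no neighbor in $U$.
Hence $N_H(Y)\subseteq N_{H_1}(Y_1)\cup M_A\cup M_S$, which gives~\eqref{eq:b}.
The proof of~\eqref{eq:c} is the same.

Finally, let $Y_2$ be a set that attains $\beta_2$, and let $Y=Y_1\cup Y_2$.
Again, the old pins in $Y$ are exactly the vertices of $A$.
Both $Y_1$ and $Y_2$ intersect $C_1\cap C_2$ in $M_A$, so $Y\cap C_j=Y_j$ for
$j=1,2$.
Every edge of $H-M_S$ is an edge of $H_1$ or of $H_2$.
Hence $N_H(Y)\subseteq N_{H_1}(Y_1)\cup N_{H_2}(Y_2)\cup M_S$, which
gives~\eqref{eq:d}.

We add \eqref{eq:b}, \eqref{eq:c} and~\eqref{eq:d}, and use
$|M_A|+|M_B|\le m-\sigma$, to obtain
\[ 2\alpha+\beta\le2\alpha_1+\beta_1+\beta_2+m+2\sigma. \]
Together with~\eqref{eq:a}, this shows that the total weight increases by at
least
\[ 2\alpha_2-m-2\sigma\ge m-4\sigma. \]
Since $|D|$ increases by $\sigma$, the lemma follows.
\end{proof}

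\begin{proof}[Proof of Theorem~\ref{thm:schemes}]
In the following sums, we sum over the applications of Rule~L1 in a run that
receives the correct answers for $S$.
By Lemmas~\ref{lem:bounded} and~\ref{lem:gain}, $\sum m\le4k$.
In each application,
\[ |P_1|+|P_2|\le|P|-\rho+2|N_H(U)|\le|P|-\rho+2m. \]
The total size of the sets $P$ of all the cells is initially $|W|$, and it is
never negative.
Therefore, $\sum\rho\le|W|+8k$.
In particular, the algorithm terminates.
By Lemma~\ref{lem:grow}, one application asks at most
$2f(U)+2|N_H(U)|\le4m+2\rho$ questions.
The total number of questions is thus at most $32k+2|W|$.

Run $\Lalg$ once for every binary string of length $32k+2|W|$, reading the
answers from the string.
Discard a run if it needs more answers or if one of its steps is undefined.
Every application of Rule~G1 or Rule~L1 asks a question, so each run takes
polynomial time.
For every $S$, some run receives the correct answers, and by
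Lemma~\ref{lem:fits} its output fits $S$.
\end{proof}

\subsection{Analysis of the main algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Suppose that a compression instance has a solution.
By Theorem~\ref{thm:schemes} and Lemmas~\ref{lem:shadow} and~\ref{lem:exact},
Rule~B1 finds a multicut of size at most $k$.
By Theorem~\ref{thm:schemes} and Lemma~\ref{lem:apx}, Rule~B2 finds a multicut
of size at most $2k$.
Thus, both algorithms are correct.

Now let $k$ denote the original parameter.
We have $|W|\le2k+1$, so every request generates $2^{O(k)}$ compression
instances, and each of them has $2^{O(k)}$ labeling schemes.
The family $\mathcal{Z}$ is computed in $O^*(2^{O(ck)})$ time, which also bounds
its size.
Each formula is solved in $O^*(2^{O(k)})$ time.
Multiplying these bounds gives the theorem.
\end{proof}

We next verify the examples of thin graphs.
If $G$ has no induced star with $c+1$ leaves, then every vertex of $S$ has
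neighbors in at most $c$ components of $G-S$, so $G$ is $c$-thin.
This covers claw-free graphs and graphs of bounded degree.

Suppose that $G$ excludes a fixed minor, so all its minors are
$\delta$-degenerate for some constant $\delta$.
We use a standard counting argument.
Choose one component for every nonempty set in $\Nb(S)$.
Go over these components, and whenever a component has two non-adjacent
neighbors, use it to add an edge between them.
The resulting graph on $S$ is a minor of $G$, so it has at most $\delta|S|$
edges and at most $2^\delta|S|$ nonempty cliques.
The neighborhoods of the unused components are distinct cliques of this graph.
Hence, $O(|S|)$ components were chosen.
Contracting each of them gives a minor with $O(|S|)$ vertices and at least
$\sum_{X\in\Nb(S)}|X|$ edges, so this sum is $O(|S|)$.

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Given an instance of \emc, attach $k+1$ pendant edges to every vertex, and let
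$G'$ be the line graph of the resulting graph.
Replace every request $\{s,s'\}$ with all the pairs that consist of a new edge
at $s$ and a new edge at $s'$.
An edge multicut of $G$ is a vertex multicut of $G'$.
Conversely, a vertex multicut of $G'$ of size at most $k$ misses a new edge at
every vertex, so the original edges in it form a multicut of $G$.
Since $G'$ is 2-thin, Theorem~\ref{thm:vertex} applies.

For \cc, we use the reduction of Demaine et al.~\cite{demaine}.
Keep the positive edges, and replace every negative edge $uv$ with a new vertex
$x$, an edge $ux$, and a request $\{x,v\}$.
A partition gives a multicut that consists of the edges that correspond to its
errors.
Conversely, the components that remain after deleting a multicut $S$ form a
partition with at most $|S|$ errors.
\end{proof}

\section{Lower bound}

We reduce from \textsc{Multicolored Clique}, which is W[1]-hard~\cite{fellows}.
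Its input is a graph whose vertices are partitioned into $\kappa\ge2$ classes,
and it asks for a clique with one vertex from each class.
By adding isolated vertices, we may assume that every class has $\nu=2^h$
vertices, where $h\ge1$.
We construct an instance of \emc\ with $k=O(\kappa h)$.
Reductions with a logarithmic budget are used for the same purpose
in~\cite{kundu}, and the two paths in our gadget resemble the selector of Cygan
et al.~\cite{cygan}.

Let $\mu=h+2$, and call a set of $\mu$ parallel edges a \emph{bundle}.
For every class we build the following gadget.
\begin{enumerate}
\item
Take two paths of bundles $u_0,\ldots,u_\nu$ and $q_0,\ldots,q_\nu$, where
$q_0=u_\nu$ and $q_\nu=u_0$.
Add the request $\{u_0,u_\nu\}$.
\item
Take a complete binary tree with leaves $w_1,\ldots,w_\nu$, from left to right,
and add an edge $w_jq_j$ for every $j\ge1$.
The leaves represent the vertices of the class.
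\item
For every node $x$ of the tree, with descendant leaves $w_a,\ldots,w_b$, add the
requests $\{x,u_{a-1}\}$ and $\{x,u_b\}$.
\end{enumerate}
The roots of all the trees are identified into a single vertex $r$.
Two leaves of different gadgets form a request if they represent non-adjacent
vertices.
Let $k_0=2\mu+h+1$ and $k=\kappa k_0$.

\begin{lemma}\label{lem:gadget}
A multicut $S$ contains at least $k_0$ edges of every gadget.
If it contains exactly $k_0$ edges of a gadget, then some leaf of this gadget is
connected to $r$ after deleting $S$.
\end{lemma}
\begin{proof}
Suppose that $S$ contains at most $k_0<3\mu$ edges of the gadget.
Both paths join $u_0$ and $u_\nu$, so $S$ contains exactly one whole bundle from
each path.
Let $u_{i-1}u_i$ be this bundle in the first path.
After deleting $S$, the vertices $u_0,\ldots,u_{i-1}$ are connected to $u_0$,
the vertices $u_i,\ldots,u_\nu$ are connected to $u_\nu$, and every $q_j$ is
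connected to $u_0$ or to $u_\nu$.

Let $\Pi$ be the path in the tree from $r$ to $w_i$.
Every node of $\Pi$ has $a\le i\le b$, so its requests force it to be separated
from both $u_0$ and $u_\nu$, and hence from every $q_j$.
There are $h+1$ edge-disjoint paths from $\Pi$ to the vertices $q_j$ that use
neither bundles nor edges of $\Pi$.
Namely, there is one path through each of the $h$ subtrees that hang from $\Pi$,
and there is the edge $w_iq_i$.
Each of these paths contains an edge of $S$.
This accounts for $k_0$ edges, so $S$ contains no edge of $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that there is a multicut of size at most $k$.
By Lemma~\ref{lem:gadget}, every gadget has a leaf that remains connected to
$r$.
No two of these leaves form a request, so they represent a clique.

Conversely, suppose that there is a clique.
Consider a gadget, and let $w_i$ be the leaf that represents the vertex of the
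clique.
Delete the bundles $u_{i-1}u_i$ and $q_{i-1}q_i$, the edge $w_iq_i$, and the $h$
tree edges that leave the path $\Pi$ from $r$ to $w_i$.
These are $k_0$ edges, and the gadget falls into three components.
The first consists of $u_0,\ldots,u_{i-1}$, $q_i,\ldots,q_\nu$, and the tree
nodes with $a>i$.
The second consists of $u_i,\ldots,u_\nu$, $q_0,\ldots,q_{i-1}$, and the tree
nodes with $b<i$.
The third is $\Pi$.
Thus, all the requests of the gadget are separated.
Leaves of different gadgets are connected only if both represent vertices of the
clique, so the remaining requests are separated as well.

We have $h\le k=\kappa(3h+5)\le8\kappa h$.
If $g(h)\ge\kappa$, then $2^{k/g(k)}\le2^{8h}=\nu^8$, and the assumed algorithm
solves the instance in polynomial time.
Otherwise, $h$ is bounded by a computable function of $\kappa$, and we can find
the clique by exhaustive search.
Therefore, \textsc{Multicolored Clique} is fixed-parameter tractable.

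For \cc, subdivide the parallel edges and make all the edges positive.
Replace every request $\{s,s'\}$ with $k+1$ new vertices, each with a positive
edge to $s$ and a negative edge to $s'$.
A partition with at most $k$ errors has to separate $s$ from $s'$, and then the
new vertices can be placed with $s$ at no cost.
Hence, the new instance is equivalent to the old one and has the same parameter.
\end{proof}

\begin{thebibliography}{99}

\bibitem{alon}
N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
\emph{Random Structures \& Algorithms}, 3(3), 1992.

\bibitem{bansal}
N.~Bansal, A.~Blum, and S.~Chawla.
Correlation clustering.
\emph{Machine Learning}, 56, 2004.

\bibitem{bodlaender}
H.~L. Bodlaender, M.~R. Fellows, P.~Heggernes, F.~Mancini, C.~Papadopoulos, and
F.~Rosamond.
Clustering with partial information.
\emph{Theoretical Computer Science}, 411, 2010.

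\bibitem{boral}
A.~Boral, M.~Cygan, T.~Kociumaka, and M.~Pilipczuk.
A fast branching algorithm for cluster vertex deletion.
\emph{Theory of Computing Systems}, 58(2), 2016.

\bibitem{bousquet}
N.~Bousquet, J.~Daligault, and S.~Thomass{\'e}.
Multicut is FPT.
\emph{SIAM Journal on Computing}, 47(1), 2018.

\bibitem{chen}
J.~Chen, Y.~Liu, and S.~Lu.
An improved parameterized algorithm for the minimum node multiway cut problem.
\emph{Algorithmica}, 55(1), 2009.

\bibitem{chitnis}
R.~Chitnis, M.~Cygan, M.~Hajiaghayi, and D.~Marx.
Directed subset feedback vertex set is fixed-parameter tractable.
\emph{ACM Transactions on Algorithms}, 11(4), 2015.

\bibitem{chu}
H.~Chu, Y.~Liu, D.~Lokshtanov, J.~Peng, K.~Tian, and M.~Xiao.
Faster parameterized vertex multicut.
arXiv:2602.13981, 2026.

\bibitem{claude}
Claude (Anthropic).
A $2^{o(n)}$ time algorithm for 3-SAT.
Hexagon preprint 2610.00577, 2026.

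\bibitem{cygan}
M.~Cygan, S.~Kratsch, M.~Pilipczuk, M.~Pilipczuk, and M.~Wahlstr{\"o}m.
Clique cover and graph separation: New incompressibility results.
\emph{ACM Transactions on Computation Theory}, 6(2), 2014.

\bibitem{demaine}
E.~D. Demaine, D.~Emanuel, A.~Fiat, and N.~Immorlica.
Correlation clustering in general weighted graphs.
\emph{Theoretical Computer Science}, 361, 2006.

\bibitem{fellows}
M.~R. Fellows, D.~Hermelin, F.~Rosamond, and S.~Vialette.
On the parameterized complexity of multiple-interval graph problems.
\emph{Theoretical Computer Science}, 410(1), 2009.

\bibitem{firbas}
A.~Firbas and M.~Sorge.
Cluster Editing in subexponential fixed-parameter time.
arXiv:2611.27956, 2026.

\bibitem{huffner}
F.~H{\"u}ffner, C.~Komusiewicz, H.~Moser, and R.~Niedermeier.
Fixed-parameter algorithms for cluster vertex deletion.
\emph{Theory of Computing Systems}, 47(1), 2010.

\bibitem{kundu}
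M.~Kundu, F.~Panolan, S.~Saurabh, J.~Xue, and M.~Zehavi.
After ETH: Foundations of subexponential parameterized algorithms.
arXiv:2612.03668, 2026.

\bibitem{lokshtanovmarx}
D.~Lokshtanov and D.~Marx.
Clustering with local restrictions.
\emph{Information and Computation}, 222, 2013.

\bibitem{lokshtanovapx}
D.~Lokshtanov, P.~Misra, M.~S. Ramanujan, S.~Saurabh, and M.~Zehavi.
FPT-approximation for FPT problems.
In \emph{Proc. SODA}, 2021.

\bibitem{marx}
D.~Marx.
Parameterized graph separation problems.
\emph{Theoretical Computer Science}, 351(3), 2006.

\bibitem{marxrazgonapx}
D.~Marx and I.~Razgon.
Constant ratio fixed-parameter approximation of the edge multicut problem.
\emph{Information Processing Letters}, 109(20), 2009.

\bibitem{marxrazgon}
D.~Marx and I.~Razgon.
Fixed-parameter tractability of multicut parameterized by the size of the
cutset.
\emph{SIAM Journal on Computing}, 43(2), 2014.

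\bibitem{naor}
J.~Naor and M.~Naor.
Small-bias probability spaces: Efficient constructions and applications.
\emph{SIAM Journal on Computing}, 22(4), 1993.

\bibitem{openai}
OpenAI.
The Exponential Time Hypothesis is false.
Preprint, October 2026.

\bibitem{razgon}
I.~Razgon and B.~O'Sullivan.
Almost 2-SAT is fixed-parameter tractable.
\emph{Journal of Computer and System Sciences}, 75(8), 2009.

\bibitem{reed}
B.~Reed, K.~Smith, and A.~Vetta.
Finding odd cycle transversals.
\emph{Operations Research Letters}, 32(4), 2004.

\bibitem{tian}
K.~Tian, M.~Xiao, and B.~Yang.
Improved parameterized algorithms for cluster vertex deletion.
\emph{Theory of Computing Systems}, 2025.

\bibitem{tsur}
D.~Tsur.
Faster parameterized algorithm for Cluster Vertex Deletion.
arXiv:1901.07609, 2019.

\end{thebibliography}

\end{document}
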